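\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\TT{{\mathbb T}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\vep{\varepsilon}
\def\area{\operatorname{area}}
\def\id{\operatorname{id}}

\title[DA diffeomorphisms: the sharp threshold]{Minimality of the stable foliation for DA diffeomorphisms: the sharp $cu$-volume threshold and non-transitive examples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an automorphism of $\TT^3$ whose eigenvalues have moduli $\lambda_s<1<\lambda_c<\lambda_u$, and let $f$ be a $C^1$ partially hyperbolic diffeomorphism isotopic to $A$. We prove that if
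$$|\det(Tf|_{E^{cu}})|\geq\lambda_u$$
everywhere, then the stable foliation of $f$ is minimal. It is $C^1$ robustly minimal provided that equality does not hold along an entire unstable leaf.

The constant $\lambda_u$ is optimal for every $A$. For any smaller constant we construct a real analytic, structurally stable example with a proper attractor. This disproves the conjecture that all partially hyperbolic diffeomorphisms isotopic to $A$ are transitive.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper asks how much recurrence is forced on a partially hyperbolic diffeomorphism by its isotopy class. A diffeomorphism is \emph{transitive} when some orbit is dense, and a property is \emph{robust} when it is shared by all $C^1$ nearby diffeomorphisms. The basic obstruction to transitivity is a \emph{trapping region}: a nonempty proper open set $V$ with $f(\overline V)\subset V$. A diffeomorphism without trapping regions is \emph{chain transitive}.

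We call a diffeomorphism $f$ of $\TT^3$ \emph{partially hyperbolic} if it preserves a continuous splitting $E^s\oplus E^c\oplus E^u$ into line bundles such that, for some metric and at every point,
$$\|Tf|_{E^s}\|<\min\{1,\|Tf|_{E^c}\|\},\qquad \max\{1,\|Tf|_{E^c}\|\}<\|Tf|_{E^u}\|.$$
Put $E^{cu}=E^c\oplus E^u$ and $E^{cs}=E^s\oplus E^c$. The bundles $E^s$ and $E^u$ integrate to the \emph{strong foliations} $\cF^s$ and $\cF^u$. When one of them is \emph{minimal}, meaning that all its leaves are dense, $f$ is topologically mixing.

Criteria for robust minimality were given by Bonatti, D\'iaz and Ures \cite{BDU}, by Pujals and Sambarino \cite{PS}, and by Avila, Crovisier and Wilkinson \cite{ACW}. Crovisier and Potrie \cite{CP} recently proved that, on a $C^1$ open and dense set of partially hyperbolic diffeomorphisms with one-dimensional center, trapping regions are the only obstruction to robust transitivity.

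Throughout the paper, $A$ is an automorphism of $\TT^3$ whose eigenvalues have moduli
$$\lambda_s<1<\lambda_c<\lambda_u,$$
and $\cD^r(A)$ is the set of $C^r$ partially hyperbolic diffeomorphisms isotopic to $A$. These are the \emph{DA diffeomorphisms}. Up to inversion, every partially hyperbolic diffeomorphism of $\TT^3$ isotopic to an Anosov automorphism is of this kind \cite{P2}. They include Ma\~n\'e's robustly transitive examples \cite{M}.

The conjecture that every DA diffeomorphism is transitive goes back to Ures \cite[Question 6.6]{U}; see \cite{HUY}. Potrie \cite{P1} proved that a DA diffeomorphism has a unique quasi-attractor and a unique quasi-repeller. He proposed these isotopy classes as the natural candidates for partial hyperbolicity to imply chain transitivity. The implication fails near certain maps with neutral center, by the Axiom A examples of Bonatti and Guelman \cite{BG} and of Shi \cite{S}. For transitivity in the conservative case, see \cite{AG}.

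Our starting point is the work of Rodriguez Hertz, Ures and Yang \cite{HUY}. Fix any Riemannian metric on $\TT^3$ and write
$$J_f(p)=|\det(Tf|_{E^{cu}(p)})|.$$
They showed that the stable foliation of $f\in\cD^2(A)$ is robustly minimal if the set $\{J_f\leq\lambda_u\}$ has zero length in each unstable leaf.

\subsection{Statement of the main result}
We first extend this criterion to $C^1$ diffeomorphisms and to the closed condition $J_f\geq\lambda_u$.

\begin{main}\label{m.criterion}
Let $f\in\cD^1(A)$ satisfy $J_f\geq\lambda_u$ everywhere.
\begin{itemize}
\item[(a)] The stable foliation of $f$ is minimal.
\item[(b)] If no unstable leaf is contained in $\{J_f=\lambda_u\}$, then the stable foliation of $f$ is robustly minimal.
\end{itemize}
\end{main}

\begin{remark}
Since $J_f$ is continuous, the hypothesis of \cite{HUY} implies both hypotheses of Theorem~\ref{m.criterion}. We do not know whether the additional hypothesis in (b) is needed for robustness.
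\end{remark}

\subsection{Structure of the proof of Theorem \ref{m.criterion}}
The proof in \cite{HUY} uses entropy and Pesin theory. Ours only measures areas inside center-unstable leaves. If $\cF^s$ is not minimal, the semiconjugacy to $A$ collapses a strip between two unstable leaves onto a curve. Such \emph{flat} strips have bounded area per unit of length, and this density cannot decrease under iteration when $J_f\geq\lambda_u$. We find two disjoint strips of maximal density whose backward iterates merge in the limit. This doubles the density, which is absurd. For (b) we study flat strips of almost maximal density for nearby maps.

\subsection{Non-transitive examples}
The constant $\lambda_u$ cannot be lowered, and the transitivity conjecture fails in every isotopy class. Let $e_c$ be a center eigenvector of $A$.

\begin{main}\label{m.example}
For every $A$ and every $\vep>0$ there is a trigonometric polynomial $\beta:\TT^3\to(-\vep,\vep)$ such that
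$$f(p)=Ap+\beta(p)e_c$$
is a DA diffeomorphism with the following properties.
\begin{itemize}
\item[(a)] For the flat metric, $(1-\vep)\lambda_u\leq J_f\leq(\lambda_c+\vep)\lambda_u$ everywhere.
\item[(b)] $f$ has a trapping region. Consequently, no diffeomorphism $C^1$ close to $f$ is chain transitive or has a minimal strong foliation.
\item[(c)] $f$ satisfies Axiom A and strong transversality, so it is structurally stable.
\end{itemize}
\end{main}

Theorem~\ref{m.example} contradicts two statements in the literature. The preprint \cite{G} asserts that all DA diffeomorphisms are chain transitive; in Remark~\ref{r.gan} we identify the step that fails for our examples. The same assertion is quoted in \cite{CP}, from a work that we have not been able to consult. It is used there to deduce that both strong foliations are minimal for an open and dense set of DA diffeomorphisms \cite[Corollary D]{CP}. By Theorem~\ref{m.example}, that corollary does not hold as stated. There is no conflict with Theorems A--C of \cite{CP}, which allow trapping regions.

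Potrie \cite{P1} pointed out that the main difficulty in building a counterexample would be to keep partial hyperbolicity in the wandering region. We handle this by separating the topology from the derivative estimates. First we construct a non-invertible map with a trapping region. It is the composition of $A$ with a map that pushes finitely many small tents onto their roofs along the center direction. Then we change the coordinate along center lines so that all center stretching lies between $1-\vep$ and $\lambda_c+\vep$. A convolution finishes the construction.

\subsection{Structure of the paper}
Section~\ref{s.prelim} contains the background. Part (a) of Theorem~\ref{m.criterion} is proved in Section~\ref{s.flat}, and part (b) in Section~\ref{s.robust}. The proof of Theorem~\ref{m.example}, in Section~\ref{s.examples}, uses only Subsection~\ref{ss.linear} and a tower lemma proved in the Appendix.

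\section{Preliminaries}\label{s.prelim}

\subsection{The linear part}\label{ss.linear}
We use linear coordinates $(x,y,z)$ in which
$$A(x,y,z)=(\pm\lambda_ux,\ \pm\lambda_cy,\ \pm\lambda_sz),\qquad e_c=(0,1,0),$$
and we write $\TT^3=\RR^3/\Gamma$. Unless otherwise stated, distances refer to the maximum norm in these coordinates. Maps and their lifts are denoted by the same letter.

The characteristic polynomial of $A$ has no rational root, so it is irreducible. Hence, in a basis of $\Gamma$, the entries of a suitably scaled eigenvector of $A$ or of its transpose form a basis of a cubic number field. This has three standard consequences:
\begin{itemize}
\item lines parallel to a coordinate axis are dense in $\TT^3$;
\item each of the functions $x,y,z$ is injective on $\Gamma$;
\item Liouville's inequality holds: $|\langle n,e_c\rangle|\geq C^{-1}\|n\|^{-2}$ for all nonzero $n$ in the dual lattice.
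\end{itemize}

From here to the end of Section~\ref{s.robust} we assume that the eigenvalues are positive. This is no loss in Theorem~\ref{m.criterion}, because its hypotheses pass from $(f,A)$ to $(f^2,A^2)$, and squaring does not change the foliations.

\subsection{Dynamical coherence and the semiconjugacy}
Let $f\in\cD^1(A)$. We work in $\RR^3$. By Franks \cite{F}, there is a unique continuous map $h:\RR^3\to\RR^3$ such that $h\circ f=A\circ h$ and $h-\id$ is $\Gamma$-periodic. It is onto, and it depends continuously on the lift $f$ in the uniform topology. The following facts are due to Potrie, Hammerlindl and Ures \cite{P2,HP,U}; see also \cite[Section 2]{P1} and \cite[Theorem 2.8]{GSXZ}.

\begin{proposition}\label{p.known}
There are invariant foliations $\cF^{cs}$ and $\cF^{cu}$ tangent to $E^{cs}$ and $E^{cu}$, which intersect in a center foliation $\cF^c$. In $\RR^3$ the following hold.
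\begin{itemize}
\item[(a)] Each leaf of $\cF^u$ meets each leaf of $\cF^{cs}$ exactly once. The same is true of $\cF^s$ and $\cF^{cu}$.
\item[(b)] The map $h$ sends each leaf of $\cF^s$, $\cF^c$, $\cF^{cs}$ or $\cF^{cu}$ onto a leaf of the corresponding foliation of $A$.
\item[(c)] Each fiber of $h$ is a point or a compact arc of a center leaf.
\end{itemize}
\end{proposition}

Write $h=(X,Y,Z)$. By (b) and (c), the leaves of $\cF^{cs}$, $\cF^{cu}$ and $\cF^c$ are exactly the level sets of $X$, $Z$ and $(X,Z)$, respectively. Also, $Y$ is monotone along each center leaf. By (a), $X$ maps each unstable leaf homeomorphically onto $\RR$.

\subsection{Profiles and strips}
We regard an unstable leaf as a curve $\sigma:\RR\to\RR^3$ with $X(\sigma(t))=t$. Its \emph{profile} is the function $Y_\sigma=Y\circ\sigma$. For $\gamma=(a,b,c)\in\Gamma$ we have
\begin{equation}\label{e.profile}
Y_{f\sigma}(\lambda_ut)=\lambda_cY_\sigma(t),\qquad Y_{\sigma+\gamma}(t+a)=Y_\sigma(t)+b.
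\end{equation}
Convergence of leaves means locally uniform convergence of these curves. If $\sigma_n(t_n)\to p$ for some times $t_n$, then $\sigma_n$ converges to the leaf through $p$. This remains true when $\sigma_n$ is a leaf of $g_n$ and $g_n\to f$ in the $C^1$ topology, since both the unstable foliation and the semiconjugacy vary continuously.

Let $\sigma$ and $\sigma'$ lie in the same center-unstable leaf, and let $I$ be a nontrivial closed interval. The \emph{strip} $[\sigma,\sigma']_I$ is the union of the center arcs from $\sigma(t)$ to $\sigma'(t)$, for $t\in I$. It is a product rectangle for $\cF^u$ and $\cF^c$, and its image under $f$ is a strip over $\lambda_uI$. Areas are measured inside center-unstable leaves, with the metric that defines $J_f$.

\begin{lemma}\label{l.compact}
\begin{itemize}
\item[(a)] Profiles have uniformly bounded oscillation on intervals of length one.
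\item[(b)] For compact $I$, the area of $[\sigma,\sigma']_I$ is continuous in $(\sigma,\sigma',I)$.
\item[(c)] The strips with $1\leq|I|\leq2$ and $|Y_\sigma-Y_{\sigma'}|\leq1$ on $I$ form a compact family modulo $\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\sigma_p$ be the leaf through $p$. The function $Y_{\sigma_p}(X(p)+t)-Y(p)$ is continuous in $(p,t)$ and periodic in $p$. This gives (a).

By Proposition~\ref{p.known}(a), a leaf of $\cF^{cu}$ or of $\cF^{cs}$ meets a small foliation box in at most one plaque. So when $(\sigma,\sigma',I)$ converges, the strips converge together with their sides, inside plaques that converge in the $C^1$ topology. The sides of the limit strip are $C^1$ arcs and have zero area. This gives (b).

For (c), translate one corner of the strip into a fixed compact set. Since $h-\id$ is bounded, the other corner on the same center leaf also stays in a compact set.
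\end{proof}

\section{Flat strips}\label{s.flat}

\begin{definition}
A strip $S=[\sigma,\sigma']_I$ is \emph{flat} if $\sigma\neq\sigma'$ and $Y_\sigma=Y_{\sigma'}$ on $I$. For compact $I$, its \emph{density} is $\area(S)/|I|$. If $f$ has a flat strip, we let $w(f)$ be the supremum of the densities of its flat strips with $1\leq|I|<\infty$.
\end{definition}

Iterates of flat strips are flat, so $w(f)>0$. By cutting strips, we may restrict the supremum to $1\leq|I|\leq2$. Lemma~\ref{l.compact} then shows that $w(f)$ is finite and attained. Since $Y$ is monotone on center leaves, all unstable leaves that run through a flat strip over $I$ have the same profile on $I$.

The next observation is essentially contained in \cite{U}.

\begin{lemma}\label{l.nonminimal}
If the stable foliation of $f\in\cD^1(A)$ is not minimal, then $f$ has a flat strip.
\end{lemma}

\begin{proof}
Let $\Lambda\subset\RR^3$ be the preimage of the closure of a non-dense stable leaf in $\TT^3$. The stable lines of $A$ are dense, so $h(\Lambda)=\RR^3$. Take a small strip $[\sigma,\sigma']_I$ disjoint from $\Lambda$, with $\sigma\ne\sigma'$. If $Y_\sigma(t)\neq Y_{\sigma'}(t)$ for some $t\in I$, then any intermediate value gives a fiber of $h$ contained in the arc from $\sigma(t)$ to $\sigma'(t)$. That fiber misses $\Lambda$, a contradiction.
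\end{proof}

The following lemma adapts the classical construction of asymptotic pairs for expansive homeomorphisms; see \cite{GH}.

\begin{lemma}\label{l.pair}
Let $f\in\cD^1(A)$, and let $\cL$ be a nonempty closed family of unstable leaves, invariant under $f$ and $\Gamma$. Then there are $\sigma,\tau\in\cL$ in the same center-unstable leaf such that $Y_\sigma-Y_\tau$ is bounded on a half-line and is not identically zero.
\end{lemma}

\begin{proof}
First, a leaf $\sigma$ and its translate by a nonzero $\gamma=(a,b,c)\in\Gamma$ have different profiles. Otherwise, by \eqref{e.profile}, the profile of $f^{-n}\sigma$ would change by $b\lambda_c^{-n}$ over every step $a\lambda_u^{-n}$. Since $a,b\neq0$ and $\lambda_c<\lambda_u$, this contradicts Lemma~\ref{l.compact}(a) for large $n$.

Take a leaf of $\cL$ and a sequence of its points tending to infinity. Translating these points into a compact set, we obtain a convergent sequence $\sigma_n$ of translates of the leaf by distinct elements of $\Gamma$. The functions $\delta_n=Y_{\sigma_{n+1}}-Y_{\sigma_n}$ are not identically zero, and they tend to zero locally uniformly. Moreover $Z(\sigma_{n+1})-Z(\sigma_n)\to0$.

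Suppose that $\sup|\delta_n|>1$ for infinitely many $n$. For these $n$, let $t_n$ be a point closest to $0$ with $|\delta_n(t_n)|=1$. Then $|t_n|\to\infty$. Translate both leaves by an element of $\Gamma$ that brings $\sigma_n(t_n)$ into a fixed compact set. The translate of $\sigma_{n+1}(t_n)$ also stays bounded. Any limit pair lies in one center-unstable leaf. The difference of its profiles has modulus $1$ at some point, and modulus at most $1$ on one side of that point.

Otherwise $0<\sup|\delta_n|\leq1$ for all large $n$. Apply to each pair the forward iterate of $f$ that brings this supremum into $(\lambda_c^{-1},1]$. This does not increase the difference between the values of $Z$. Let $t_n$ be a point where the new profiles differ by at least $\lambda_c^{-1}$, and pass to a limit as before.
\end{proof}

Part (a) of Theorem~\ref{m.criterion} follows from Lemma~\ref{l.nonminimal} and the next proposition.

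\begin{proposition}\label{p.noflat}
If $f\in\cD^1(A)$ and $J_f\geq\lambda_u$ everywhere, then $f$ has no flat strip.
\end{proposition}

\begin{proof}
Suppose otherwise, and put $w=w(f)$. The map $f$ multiplies $|I|$ by $\lambda_u$ and areas by at least $\lambda_u$, so it does not decrease densities. Therefore every flat strip has density at most $w$, however short its interval is.

Take a flat strip $S$ of density $w$. Its portion over any subinterval must have density exactly $w$. The same then holds for each $f^n(S)$, $n\geq0$.

Call a pair $(\sigma,\sigma')$ \emph{maximal} if $[f^j\sigma,f^j\sigma']_I$ is flat and has density $w$, for every $j\in\ZZ$ and every compact $I$. Translate the middle of $f^n(S)$ into a compact set and let $n\to\infty$. By Lemma~\ref{l.compact}, a subsequence converges to a maximal pair. The same lemma shows that the family $\cL$ of leaves belonging to some maximal pair is closed. It is invariant under $f$ and $\Gamma$.

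Let $\sigma,\tau\in\cL$ be given by Lemma~\ref{l.pair}, and complete them to maximal pairs $(\sigma,\sigma')$ and $(\tau,\tau')$. The strips $[\sigma,\sigma']_\RR$ and $[\tau,\tau']_\RR$ are disjoint, because a common unstable leaf would force $Y_\sigma=Y_\tau$. We have $|Y_\sigma-Y_\tau|\leq C$ on $[0,\infty)$ or on $(-\infty,0]$. Let $I$ be $[0,1]$ or $[-1,0]$ accordingly.

Let $S_n$ be the smallest strip over $I$ that contains both
$$[f^{-n}\sigma,f^{-n}\sigma']_I\quad\text{and}\quad[f^{-n}\tau,f^{-n}\tau']_I.$$
Its area is at least $2w$, and the profiles of its two boundary leaves differ by at most $C\lambda_c^{-n}$ on $I$. By Lemma~\ref{l.compact}, translates of $S_n$ accumulate on a flat strip of density at least $2w$. This contradicts $0<w<\infty$.
\end{proof}

\section{Robust minimality}\label{s.robust}

We prove part (b) of Theorem~\ref{m.criterion}. Assume that $J_f\geq\lambda_u$, that $g_n\to f$ in the $C^1$ topology, and that no $g_n$ has a minimal stable foliation. We must find an unstable leaf of $f$ inside $\{J_f=\lambda_u\}$.

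By Lemma~\ref{l.nonminimal}, $w_n=w(g_n)$ is defined. Choose flat strips $S_n=[\sigma_n,\sigma_n']_{I_n}$ for $g_n$, of density $w_n$ and with $1\leq|I_n|\leq2$. After translating and passing to a subsequence, $I_n\to I$ and $\sigma_n$ converges to an unstable leaf $\sigma$ of $f$.

\begin{lemma}
The maximal length of the center arcs of $S_n$ tends to zero.
\end{lemma}

\begin{proof}
Otherwise, along a subsequence, there are $t_n\in I_n$ and $q_n\in S_n$ such that $q_n$ is joined to $\sigma_n(t_n)$ by a center arc of a fixed small length. The center bundles of $g_n$ converge uniformly, so these two points stay a definite distance apart. The unstable leaf of $q_n$ has the same profile as $\sigma_n$ on $I_n$. In the limit we obtain a flat strip for $f$, contrary to Proposition~\ref{p.noflat}.
\end{proof}

Let $\nu_n$ be the area measure of $S_n$ divided by $w_n$. Its mass is $|I_n|$. By the lemma, we may assume that $\nu_n$ converges to a measure $\nu$ of mass $|I|$ carried by $\sigma(I)$.

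If $I'\subset I_n$ is a compact interval and $\lambda_u^N|I'|\geq1$, the definition of $w_n$ gives
$$\int_{[\sigma_n,\sigma_n']_{I'}}J_{g_n^N}\,d\nu_n=\frac{\area\big(g_n^N[\sigma_n,\sigma_n']_{I'}\big)}{w_n}\leq\lambda_u^N|I'|.$$
Now fix $N$ and a compact interval $I'\subset I$ with $\lambda_u^N|I'|>1$. Apply this inequality to the intersection of $I_n$ with a small neighborhood of $I'$. Letting $n\to\infty$ and then shrinking the neighborhood, we obtain
\begin{equation}\label{e.limit}
\int_{\sigma(I')}J_{f^N}\,d\nu\leq\lambda_u^N|I'|.
\end{equation}

Since $J_{f^N}\geq\lambda_u^N$ and $N$ is arbitrary, $\nu(\sigma(I'))\leq|I'|$ for all intervals $I'\subset I$. The total mass is $|I|$, so $\nu$ is the image of Lebesgue measure under $\sigma|_I$. In particular, its support is all of $\sigma(I)$.

Taking $I'=I$ in \eqref{e.limit}, we see that $J_{f^N}=\lambda_u^N$ on $\sigma(I)$ for every $N\geq1$. Hence $J_f=\lambda_u$ on all the arcs $f^N(\sigma(I))$. Their lengths tend to infinity, so in $\TT^3$ they accumulate on a complete unstable leaf. That leaf lies in $\{J_f=\lambda_u\}$, and Theorem~\ref{m.criterion} is proved.

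\section{Examples}\label{s.examples}

In this section the eigenvalues may have any signs. Lines and segments parallel to $e_c$ are called \emph{vertical}, and $|c|$ denotes the length of a vertical segment $c$. A \emph{vertical map} is a map $p\mapsto p+\varphi(p)e_c$, with $\varphi$ continuous and $\Gamma$-periodic, which is nondecreasing on each vertical line. Compositions and convex combinations of vertical maps are vertical.

The topological part of the construction is the following statement. Its proof occupies Subsections~\ref{ss.roofs}--\ref{ss.trap}.

\begin{proposition}\label{p.model}
There are a Lipschitz vertical map $\psi_0$, open sets $U,V\subset\TT^3$ with $\emptyset\neq V\neq\TT^3$, and an integer $m\geq1$ such that, for $g_0=A\circ\psi_0$:
\begin{itemize}
\item[(a)] $g_0(\overline V)\subset V$;
\item[(b)] $\psi_0$ is constant on every vertical segment contained in $U$;
\item[(c)] $\overline V\subset\bigcup_{0\leq j<m}g_0^{-j}(U)$.
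\end{itemize}
\end{proposition}

\subsection{Roofs over the base of a tower}\label{ss.roofs}
Let $\cS\subset\TT^3$ be the union of the stable lines of the periodic points of $A$. It is an invariant countable union of lines parallel to the $z$-axis. Call a set $B$ \emph{$k$-separated} if $B\cap A^jB=\emptyset$ for $1\leq j\leq k$. We need a version of the topological towers of Bonatti and Crovisier \cite{BC}. A proof is given in the Appendix.

\begin{lemma}\label{l.tower}
For every $k\geq1$ there is a compact $k$-separated set $B\subset\TT^3$ such that every $p\notin\cS$ satisfies $A^np\in B$ for some $n\geq1$.
\end{lemma}

Fix $k$ so large that
\begin{equation}\label{e.k}
10\cdot60^3\sum_{n>k}(\lambda_c/\lambda_u)^n<1.
\end{equation}
Take $B$ from the lemma, and a compact neighborhood $B^+$ of $B$ that is still $k$-separated. The fixed point $0$ is not in $B^+$. Choose $r>0$ so small that cubes of radius $10r$ embed in $\TT^3$, the $6r$-neighborhood of $B$ lies in $B^+$, and
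\begin{equation}\label{e.r}
d(0,B^+)>\frac{6r\lambda_c}{\lambda_c-1}.
\end{equation}

Let $\{v_i\}$ be a maximal subset of $B$ with mutual distances at least $r/2$. Let $\Pi_0$ be the projection to $\TT^3$ of the plane $z=0$. For each $i$, call a number $z$ \emph{marked} if $v_i+(0,0,z)\in\Pi_0$. Marked numbers are dense. Choose a compact interval $I_i$ with marked endpoints and $[-r,r]\subset I_i\subset[-2r,2r]$. The $i$-th \emph{roof} is
$$G_i=v_i+\{(x,\ 3r-|x|,\ z):\ |x|\leq5r,\ z\in I_i\}.$$
In $\RR^3$, a line parallel to the $z$-axis meets at most one vertical translate of a given roof. So, after moving each $v_i$ vertically by less than $r/12$, we may assume that the compact set $G=\bigcup_iG_i$ is disjoint from $\cS$. This does not change the marked numbers.

The points $v_i$ are now more than $r/3$ apart. The cubes $v_i+[-5r,5r]^3$ contain the roofs and lie in $B^+$. The open set
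$$O=\bigcup_i\big(v_i+(-r,r)^3\big)$$
contains $B$. By Lemma~\ref{l.tower} and compactness, there is $M$ such that every $q\in G$ satisfies $A^nq\in O$ for some $1\leq n\leq M$. We follow each point of $G$ up to its first such visit:
$$P=\bigcup_{n=1}^M\{A^nq:\ q\in G,\ A^jq\notin O\text{ for }1\leq j<n\}.$$
This set is compact and nonempty, and
\begin{equation}\label{e.P}
0\notin P,\qquad A(G)\subset P,\qquad A(P\setminus O)\subset P,\qquad P\subset\bigcup_{0\leq j<M}A^{-j}(O).
\end{equation}

\subsection{The tents}
The returning images of the roofs are almost horizontal. This leaves room under each roof for a floor that avoids $P$.

\begin{lemma}\label{l.floor}
For every $i$ and every $z_0\in I_i$ there is $t\in(-2r,-r)$ such that the segment $v_i+[-5r,5r]\times\{t\}\times\{z_0\}$ is disjoint from $P$.
\end{lemma}

\begin{proof}
Let $D$ be the square $v_i+[-5r,5r]^2\times\{z_0\}$. Both $D$ and $G$ lie in $B^+$, so $D\cap A^nG=\emptyset$ for $1\leq n\leq k$.

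Let $n>k$ and lift $D$ to $\RR^3$. The rectangle $A^{-n}D$ lies in a cube of radius $5r$. If a lifted roof meets it, the corresponding lift of $v_j$ lies in the concentric cube of radius $10r$. These lifts are more than $r/3$ apart, so there are at most $60^3$ of them.

Each of these roofs meets the plane of $A^{-n}D$ in the graph of a $1$-Lipschitz function of $x$. Hence $D\cap A^nG$ is covered by at most $60^3$ graphs of $(\lambda_c/\lambda_u)^n$-Lipschitz functions, each defined on an interval of length at most $10r$. By \eqref{e.k}, the projection of $D\cap P$ to the $y$-axis has measure less than $r$. It therefore cannot cover $(-2r,-r)$.
\end{proof}

Since $P$ is compact, the same $t$ works for all $z$ near $z_0$. We can therefore cut each $I_i$ at marked numbers into finitely many closed intervals $I$, each with a value of $t$ that works for all $z\in I$. To each of them we associate the \emph{tent}
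$$\Delta=v_i+\{(x,y,z):\ t\leq y\leq3r-|x|,\ z\in I\}.$$
This is a triangular prism. Its boundary consists of a \emph{roof} contained in $G$, a \emph{floor} $\{y=t\}$ disjoint from $P$, and two \emph{ends} $\{z\in\partial I\}$ contained in $\Pi_0$. There are finitely many tents, and they may overlap. Every point of $O$ lies in some tent, strictly below its roof. Let $\Sigma$ be the union of all floors and all ends; it is compact.

In the coordinates centered at $v_i$, put $\varphi_\Delta=3r-|x|-y$ on $\Delta$. Put $\varphi_\Delta=0$ elsewhere. Thus $0\leq\varphi_\Delta\leq5r$, and on $\Delta$ this function is the vertical distance to the roof. Define
$$\varphi=\max_\Delta\varphi_\Delta,\qquad g_*(p)=A\big(p+\varphi(p)e_c\big).$$
The map $g_*$ is continuous outside $\Sigma$. Moreover,
\begin{equation}\label{e.gstar}
\varphi>0\text{ on }O,\qquad g_*(p)=Ap\ \text{ if }\varphi(p)=0,\qquad g_*(p)\in A(G)\ \text{ if }\varphi(p)>0.
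\end{equation}

\subsection{An invariant set that avoids the discontinuities}
The floors avoid $P$ by construction. The ends need not, but they lie in the unstable plane of a fixed point outside $P$.

\begin{lemma}\label{l.K}
We have $g_*(P)\subset P$. Moreover, there are $n_0\geq1$ and a compact set $K\subset P\setminus\Sigma$ such that $g_*^{n_0}(P)\subset K$ and $g_*(K)\subset K$.
\end{lemma}

\begin{proof}
Write $p\to p'$ if one of the following holds:
\begin{itemize}
\item $p\notin O$ and $p'=Ap$;
\item $p$ belongs to a tent $\Delta$ and $p'=A(p+\varphi_\Delta(p)e_c)$.
\end{itemize}
This is a closed relation on $\TT^3$, and $p\to g_*(p)$ for every $p$. By \eqref{e.P}, if $p\in P$ and $p\to p'$, then $p'\in P$.

Let $K_n$ be the set of final points $p_0$ of chains $p_n\to\dots\to p_1\to p_0$ in $P$. The sets $K_n$ are compact and decreasing. They satisfy $g_*^n(P)\subset K_n$ and $g_*(K_n)\subset K_n$, and they miss the floors. It remains to show that $K_n$ misses the ends for large $n$.

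Suppose that the final point $p_0$ of such a chain lies in an end. Then $p_0$ has a lift in the plane $z=0$ with $\|p_0\|\leq C_0$, where $C_0$ depends only on the finite family of tents. Lift the rest of the chain so that
$$p_{j+1}=A^{-1}p_j-s_je_c,\qquad0\leq s_j\leq5r.$$
Here $s_j=0$ unless $p_{j+1}$ projects into $B^+$. All these lifts lie in the plane $z=0$, where $A^{-1}$ has norm $\lambda_c^{-1}$. Hence
$$\|p_j\|\leq C_0\lambda_c^{-j}+\frac{5r\lambda_c}{\lambda_c-1}.$$
By \eqref{e.r}, there is $j_0$, independent of the chain, such that $p_j$ does not project into $B^+$ for $j\geq j_0$. So $s_j=0$ for $j\geq j_0$, and $\|p_n\|\leq C_1\lambda_c^{-n}$ with $C_1$ independent of the chain. Since $p_n$ projects into $P$ and $d(0,P)>0$, this bounds $n$. We take $K=K_{n_0}$ with $n_0$ beyond that bound.
\end{proof}

\subsection{The trapping region}\label{ss.trap}

\begin{proof}[Proof of Proposition~\ref{p.model}]
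The open set $V_0=\bigcup_{0\leq j<M}A^{-j}(O)$ contains $P$ and does not contain $0$. Let $p\in V_0$. By \eqref{e.gstar}, its $g_*$-orbit follows its $A$-orbit as long as $\varphi$ vanishes. So there is $j<M$ with $\varphi(g_*^jp)>0$, and then $g_*^{j+1}p\in A(G)\subset P$. With $m=M+n_0$, Lemma~\ref{l.K} gives
\begin{equation}\label{e.absorb}
g_*^m(V_0)\subset K.
\end{equation}

We now remove the discontinuities. For $\delta>0$ and a tent $\Delta$ with data $t$ and $I$, put
$$\varphi_\Delta^\delta=\min\Big\{3r-|x|-y,\ \frac{y-t}{\delta},\ \frac{d(z,\partial I)}{\delta}\Big\}\quad\text{on }\Delta,$$
and $\varphi^\delta_\Delta=0$ elsewhere. This function vanishes on $\partial\Delta$, so it is Lipschitz on $\TT^3$. Inside $\Delta$, the function $y+\varphi^\delta_\Delta$ is a minimum of three nondecreasing functions of $y$. Hence it is nondecreasing along entire vertical lines, and
$$\psi_0(p)=p+\max_\Delta\varphi_\Delta^\delta(p)\,e_c$$
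is a Lipschitz vertical map. On the open set $N=\{p:d(p,\Sigma)>5r\delta\}$ we have $\varphi^\delta_\Delta=\varphi_\Delta$ for all $\Delta$, so $g_0=g_*$ there. Fix $\delta$ so small that $K\subset N$.

Let $U$ be the open set $N\cap\{\varphi>0\}$. Near a point of $N$, each function $y+\varphi_\Delta$ equals either $y$, or the maximum of $y$ and a function of $x$. So near a point of $U$, the function $y+\varphi$ does not depend on $y$. This proves (b).

The set $V_1=V_0\cap\bigcap_{0\leq j<m}g_0^{-j}(N)$ is an open neighborhood of $K$. On it, $g_0^j=g_*^j$ for $0\leq j\leq m$. Thus every point of $V_1$ visits $U$ before time $m$, and $g_0^m(V_1)\subset K$ by \eqref{e.absorb}. The continuous function
$$\ell(p)=\sum_{j=0}^{m-1}2^j\,d(g_0^jp,K)$$
vanishes exactly on $K$, and $\ell(g_0p)\leq\ell(p)/2$ for $p\in V_1$. Choose $\rho>0$ with $\{\ell\leq\rho\}\subset V_1$. Then $V=\{\ell<\rho\}$ satisfies (a) and (c). It contains the nonempty set $K$ and does not contain $0$.
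\end{proof}

\subsection{A change of the center coordinate}
Reducing $\vep$ if necessary, we assume that
$$\kappa_-:=1-\vep>\lambda_s\qquad\text{and}\qquad\kappa_+:=\lambda_c+\vep<\lambda_u.$$
We will measure vertical segments by a weighted sum over their iterates. The idea is that of Lyapunov metrics, and of Parry's constant slope models for interval maps \cite{Pa}.

\begin{proposition}\label{p.F}
There is a homeomorphism $F=A+\beta_0e_c$ of $\TT^3$, with $|\beta_0|<\vep$ and $A^{-1}F$ vertical, which has a trapping region $W$. Moreover, there are $n_1\geq1$ and $\kappa<1$ such that every vertical segment $c$ satisfies:
\begin{itemize}
\item[(a)] $\kappa_-|c|\leq|Fc|\leq\kappa_+|c|$;
\item[(b)] $|Fc|\geq\lambda_c|c|$ if $c\cap W=\emptyset$;
\item[(c)] $|Fc|\leq\kappa|c|$ if $c\subset F^{n_1}(W)$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: an invertible model.} For $0<\eta<1$, put $\psi=(1-\eta)\psi_0+\eta\id$ and $g=A\circ\psi$. Then $g$ is a homeomorphism. For small $\eta$, properties (a) and (c) of Proposition~\ref{p.model} hold for $g$, by compactness.

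Let $L\geq1$ be a Lipschitz constant for $\psi_0$. The map $\psi$ multiplies vertical lengths by at most $L$, and by exactly $\eta$ inside $U$. A vertical segment $c\subset V$ can be cut into pieces, each of which is sent into $U$ before time $m$. So, for small $\eta$,
\begin{equation}\label{e.contract}
|g^mc|\leq\eta(\lambda_cL)^m|c|\leq\tfrac12\kappa_-^m|c|\qquad\text{for }c\subset V.
\end{equation}
Fix such an $\eta$. Below, $C$ denotes constants independent of the iterate and of the segment.

\emph{Step 2: the new coordinate.} Choose a smooth function $\chi\geq0$ on $\TT^3$, with mean $1$ and $\{\chi>0\}=V$. By Liouville's inequality, the equation $\partial_y\xi=\chi-1$ has a smooth periodic solution, obtained by dividing Fourier coefficients. The map $\Xi=\id+\xi e_c$ is vertical, and $|\Xi c|=\int_c\chi$.

For every $n\in\ZZ$ the map $A^{-n}g^n$ is vertical, and in the uniform norm
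$$\|A^{-n-1}g^{n+1}-A^{-n}g^n\|=\|A^{-n}(\psi-\id)g^n\|\leq C\lambda_c^{-n}.$$
So the limit $h=\lim_{n\to+\infty}A^{-n}g^n$ exists, is vertical, and satisfies $hg=Ah$. The maps $A^{-n}\Xi g^n$ are also vertical, and
$$\|A^{-n}\Xi g^n-\id\|\leq C\max\{1,\lambda_c^{-n}\}.$$

Put $a_n=\kappa_+^{-n}$ for $n\geq0$ and $a_n=\kappa_-^{-n}$ for $n\leq0$. Since $\kappa_-<1$ and $\kappa_+>\lambda_c$, we have $\sum_na_n\max\{\lambda_c^n,1\}<\infty$. Hence the series in
$$H=h+\theta\sum_{n\in\ZZ}a_n\lambda_c^n\,(A^{-n}\Xi g^n-h)$$
converges uniformly. Fix $\theta>0$ so small that
$$\theta':=1-\theta\sum_na_n\lambda_c^n>0\qquad\text{and}\qquad(1+\lambda_c)\|H-h\|<\vep.$$
Then $H$ is a convex combination of vertical maps, so it is vertical.

For a vertical segment $c$, define
$$\mu_0(c)=\theta'|hc|,\qquad\mu_-(c)=\theta\sum_{n\leq0}a_n\int_{g^nc}\chi,\qquad\mu_+(c)=\theta\sum_{n\geq1}a_n\int_{g^nc}\chi.$$
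We have $a_{n-1}=\kappa_-a_n$ for $n\leq0$, and $a_{n-1}=\kappa_+a_n$ for $n\geq1$. Therefore
\begin{equation}\label{e.H}
\begin{split}
|Hc|&=\mu_0(c)+\mu_-(c)+\mu_+(c),\\
|Hgc|&=\lambda_c\,\mu_0(c)+\kappa_-\,\mu_-(c)+\kappa_+\,\mu_+(c).
\end{split}
\end{equation}

\emph{Step 3: the induced map.} The map $H$ sends each vertical line onto itself, and its fibers are points or vertical segments. By \eqref{e.H}, $g$ permutes these fibers. So the relation $F\circ H=H\circ g$ defines a homeomorphism $F$ of $\TT^3$. The map $A^{-1}F$ is vertical, and
$$\|F-A\|=\|Hg-AH\|\leq(1+\lambda_c)\|H-h\|<\vep.$$
Property (a) follows from \eqref{e.H}.

A nontrivial vertical segment that meets $V$ has $\mu_->0$. Hence the fiber of $H$ through a point of $V$ is that point alone. It follows that $W=H(V)$ is the complement of the compact set $H(\TT^3\setminus V)$, so it is open, nonempty and proper. Also $F(\overline W)=H(g(\overline V))\subset W$.

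A vertical segment disjoint from $W$ is $Hc$ for some $c$ disjoint from $V$. The backward iterates of $c$ also miss $V$, so $\mu_-(c)=0$. Now \eqref{e.H} gives (b).

Finally, let $n_1=ml+1$ with $l\geq1$. A vertical segment in $F^{n_1}(W)$ is $Hc$ for some $c\subset g^{n_1}(V)$. By \eqref{e.contract}, $|g^nc|\leq C|c|$ for all $n\geq0$. Hence $\mu_0(c)=0$ and $\mu_+(c)\leq C|c|$, with $C$ independent of $l$. On the other hand, $g^{-ml}c$ lies in the compact set $g(\overline V)\subset V$, on which $\chi\geq\chi_0>0$. Using \eqref{e.contract} again,
$$\mu_-(c)\geq\theta\chi_0\,\kappa_-^{ml}\,|g^{-ml}c|\geq\theta\chi_0\,2^l|c|.$$
By \eqref{e.H}, $|Hgc|\leq(\kappa_-+C2^{-l})|Hc|$. This gives (c) when $l$ is large.
\end{proof}

\subsection{Partial hyperbolicity}
Let $\beta$ be the convolution of $\beta_0$ with a Fej\'er kernel on $\TT^3$, and put $f=A+\beta e_c$. Then $\beta$ is a trigonometric polynomial with $|\beta|<\vep$. As the order of the kernel grows, $f$ tends uniformly to $F$.

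By Proposition~\ref{p.F}(a), $\beta_0$ is Lipschitz along vertical lines. The vertical derivative of $F$ is $\pm D_0$, where the sign is that of the center eigenvalue and $\kappa_-\leq D_0\leq\kappa_+$ almost everywhere. Let $D$ be the convolution of $D_0$ with the same kernel. The kernel is nonnegative and has mass one, so $\kappa_-\leq D\leq\kappa_+$. We have
$$Tf=\begin{pmatrix}\pm\lambda_u&0&0\\ \partial_x\beta&\pm D&\partial_z\beta\\0&0&\pm\lambda_s\end{pmatrix}.$$
The map $A^{-1}f$ is smooth and vertical, with positive vertical derivative. So $f$ is a diffeomorphism, and for the same reason $A+t\beta e_c$, $0\leq t\leq1$, is an isotopy.

In an orthonormal frame for the metric $dx^2+\omega^2dy^2+dz^2$, the two off-diagonal entries are multiplied by $\omega$. They become arbitrarily small as $\omega\to0$. Since $\lambda_s<\kappa_-\leq D\leq\kappa_+<\lambda_u$, the cone criterion shows that $f$ is partially hyperbolic. The bundles $E^c$, $E^{cu}$ and $E^{cs}$ are those of $A$. Thus $J_f=\lambda_uD$ for every flat metric, which proves part (a) of Theorem~\ref{m.example}.

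\subsection{The attractor and the repeller}
The sets $T_1=F^{n_1+1}(W)$ and $T_2=F^{-1}(W)$ are trapping regions for $F$, and
$$F^{n_1+3}(\overline{T_2})\subset T_1\subset T_2.$$
These conditions are open in the uniform topology, so they hold for $f$ when the kernel has large order.

The compact set $\overline{T_1}$ lies in the open set $F^{n_1}(W)$, where $D_0\leq\kappa$ almost everywhere. The compact set $\TT^3\setminus T_2$ lies in the open set $\TT^3\setminus\overline W$, where $D_0\geq\lambda_c$ almost everywhere. So, again for large order,
\begin{equation}\label{e.D}
D<1\ \text{ on }\overline{T_1},\qquad D>1\ \text{ on }\TT^3\setminus T_2.
\end{equation}

Consider the attractor--repeller pair
$$Q=\bigcap_{n\geq0}f^n(\overline{T_2})\subset T_1,\qquad R=\bigcap_{n\geq0}f^{-n}(\TT^3\setminus T_2).$$
These sets are compact, nonempty and disjoint. As for any trapping region, $Q$ is a union of unstable leaves and $R$ is a union of stable leaves. So neither strong foliation is minimal. The same argument applies to every $C^1$ nearby diffeomorphism, since $T_2$ remains a trapping region. This proves part (b).

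The chain recurrent set of $f$ lies in $Q\cup R$. By \eqref{e.D}, $Q$ is hyperbolic with stable bundle $E^{cs}$, and $R$ is hyperbolic with unstable bundle $E^{cu}$. Hence $f$ satisfies Axiom A.

A point outside $R$ is attracted to $Q$. Its stable manifold is therefore tangent to $E^{cs}$, and its unstable manifold contains its leaf of $\cF^u$. A point of $R$ has unstable manifold tangent to $E^{cu}$ and stable manifold tangent to $E^s$. Thus strong transversality holds, and $f$ is structurally stable by Robbin's theorem \cite{R}. This completes the proof of Theorem~\ref{m.example}.

\begin{remark}\label{r.gan}
In our direction of time, \cite[Lemma 3.1(6)]{G} states that a center leaf meets a proper quasi-attractor in at most one fiber of the semiconjugacy. By Lemma~\ref{l.pair}, this is false for our examples. The proof in \cite{G} produces a fiber containing two points of the quasi-attractor, with a point of the support of the measure of maximal entropy between them. It then asserts that nontrivial fibers fill a neighborhood of the middle point. That would follow if the unstable leaves of the two outer points bounded a flat strip on both sides of the fiber. But two profiles that agree at a point need not agree near it.
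\end{remark}

\appendix

\section{Proof of Lemma~\ref{l.tower}}

Among the planes parallel to a given coordinate plane, only countably many have a periodic projection to $\TT^3$. Choose a non-periodic one in each of the three directions, and let $\Pi$ be the union of their projections. Projections of parallel planes are equal or disjoint, so every orbit of $A$ meets $\Pi$ at most three times. Each of the three projections is dense. So every point has arbitrarily small closed box neighborhoods with boundary in $\Pi$.

Put $T=9k+4$. Let $C$ be the complement of a small open neighborhood of the finitely many points of period at most $T$. By hyperbolicity, a forward orbit that never meets $C$ lies in $\cS$. Cover $C$ by compact sets $C_1,\dots,C_l$, each contained in a $T$-separated open set $W_i$.

We construct compact $k$-separated sets $\emptyset=B_0\subset B_1\subset\dots\subset B_l$, with $\partial B_i\subset\Pi$, such that every point of $C_i$ has a positive iterate in $B_i$. Then $B=B_l$ proves the lemma.

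Given $B_{i-1}$, let $E$ be the compact set of points $p\in C_i$ such that none of $Ap,\dots,A^Tp$ lies in the interior of $B_{i-1}$. For $p\in E$, at most three of these iterates lie in $B_{i-1}$. The four intervals
$$[t-k,t+k],\qquad t\in\{2k+1,\ 2(2k+1),\ 3(2k+1),\ 4(2k+1)\},$$
are disjoint and contained in $[1,T]$. So for one of these values $t=t(p)$ we have $A^{t+j}p\notin B_{i-1}$ for all $|j|\leq k$. Choose a closed box neighborhood $D_p$ of $A^tp$ such that
$$\partial D_p\subset\Pi,\qquad D_p\subset A^t(W_i),\qquad A^j(D_p)\cap B_{i-1}=\emptyset\ \text{ for }|j|\leq k.$$
Finitely many of the sets $A^{-t(p)}(D_p)$ cover $E$. Let $B_i$ be the union of $B_{i-1}$ and the corresponding boxes.

It remains to check separation among the new boxes. Let $1\leq j\leq k$. The integer $t(p)+j-t(p')$ is nonzero, because $t(p)-t(p')$ is a multiple of $2k+1$. Its modulus is at most $T$. Since $W_i$ is $T$-separated, $A^j(D_p)\cap D_{p'}=\emptyset$. Hence $B_i$ is $k$-separated. \qed

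\end{document}
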